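# Tolerant testing of monotone functions via local preconditioning

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the query complexity of tolerant monotonicity testing over $\{0,1\}^n$, up to polylogarithmic factors in the exponent. Fix any constant $\kappa\in(0,1)$, and let $\varepsilon$ lie between $1/\mathrm{poly}(n)$ and a small constant. Distinguishing functions that are $\kappa\varepsilon$-close to monotone from those that are $\varepsilon$-far takes
$$2^{\tilde\Theta\left(\min\{n^{1/3},\ n^{1/4}/\sqrt\varepsilon\}\right)}$$
adaptive queries. The upper bound improves on the $2^{\tilde O(\sqrt n)}$-query tester of Lange, Rubinfeld and Vasilyan (FOCS '22), which also needs $\kappa<1/2$. It beats the $2^{\Omega(\sqrt n)}$ lower bound known for non-adaptive testers at $\varepsilon=\Theta(n^{-1/2})$, so adaptivity helps for this problem.

Our tester locally simulates a convex optimization method. Its main ingredient is an input-dependent preconditioner, built from maximal independent sets and applied by random walks. We also prove that local correction of monotonicity needs $2^{\Omega(\sqrt n)}$ queries, so tolerant testing is strictly easier than correction.

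## 1 Introduction

**Tolerant monotonicity testing.** We study the following problem, in the model of [PRR06]:

> *Given query access to $f:\{0,1\}^n\to\{0,1\}$, accept if $f$ is $\kappa\varepsilon$-close to a monotone function, and reject if it is $\varepsilon$-far from every monotone function.*

For $\kappa=0$ and constant $\varepsilon$, $\tilde O(\sqrt n)$ queries suffice [KMS18]. Polynomially many queries suffice when $1/\kappa$ exceeds $\sqrt n$ by a logarithmic factor [PRW22]. Constant $\kappa$ corresponds to approximating the distance to monotonicity within a constant factor, and this case has been poorly understood.

Lange, Rubinfeld and Vasilyan [LRV22] handle $\kappa<1/2$ with $n^{O(\sqrt{n\log(1/\varepsilon)})}$ queries. Lange and Vasilyan [LV23] handle every constant $\kappa<1$ with $2^{\tilde O(\sqrt n/\varepsilon)}$ samples. Exponential lower bounds have been published for non-adaptive testers [PRW22, CDL+24]. For adaptive testers, the best published bound we know of is almost $\sqrt n$, inherited from ordinary testing [CCC+25].

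We give upper and lower bounds that match up to polylogarithmic factors in the exponent. The exponent grows as $n^{1/4}/\sqrt\varepsilon$ until $\varepsilon$ falls to $n^{-1/6}$. From then on it stays at $n^{1/3}$.

**The power of adaptivity.** Both [PRW22] and [CDL+24] ask whether adaptivity helps in tolerant monotonicity testing. We show that it does. At $\varepsilon=\Theta(n^{-1/2})$, non-adaptive testers need $2^{\Omega(\sqrt n)}$ queries [CDL+24], while ours makes $2^{\tilde O(n^{1/3})}$.

**Testing versus correction.** The tester of [LRV22] compares $f$ with the output of a *local corrector*, which gives query access to a nearby monotone function. We show that every such corrector needs $2^{\Omega(\sqrt n)}$ queries. Their corrector is therefore essentially optimal, and a faster tester must work differently.

### 1.1 Testing via local optimization

Our tester searches for a real-valued function that is close to $f$ and only approximately monotone. It evaluates the iterates of the search at individual points, by recursion.

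Violations between points at distance at most $L$ are handled by maximal matchings, as in [LRV22], at cost $n^{O(L)}$. Longer violations are handled by a quadratic penalty on decreasing edges. Each iteration for the penalized problem solves a weighted Laplacian system. Random walks evaluate the solution at a point with polynomial overhead, so $k$ iterations cost $\mathrm{poly}(n)^k$.

About $\sqrt K$ iterations are needed, where $K\varepsilon$ is the weighted energy of the nearest monotone function $q$. Unit weights give $K=\sqrt n/\varepsilon$, which is too large when $\varepsilon$ is small.

### 1.2 Our preconditioner

We want small weights on the edges where $q$ changes unexpectedly, but we do not know $q$. We also need weights large enough that long violations are still penalized.

The useful fact is that $q$ changes at most once along a monotone path. We build the weights by packing short paths, with a profile that tapers along each path. If $q$ changes on such a path, then the next stretch of the path lies in a fixed set of measure $O(\varepsilon)$. Charging to that stretch gives $K=\tilde O(n/L)$.

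Maximality of the packing shows that every short path has small total resistance, and a routing argument shows that this suffices for soundness. Balancing $L$ against $\sqrt{n/L}$ gives the exponent $n^{1/3}$.

### 1.3 Other related work

Local matchings were combined with convex optimization in [LV23], where the optimization is global and runs over low-degree polynomials. Our routing argument uses a thresholded implicit step of the directed heat flow of [Fer24, FF25]. The connection between directed isoperimetry and routing is developed in [CS24].

Our inner iteration is Peaceman–Rachford splitting [LM79], with the rate analyzed in [GB17]. Evaluating Laplacian systems locally by random walks is studied in [AKP19].

Our hard instances build on Talagrand's random DNF [Tal96], used for monotonicity lower bounds in [BB16, CDL+24]. They also use the "action variables" of [PRW22, CDL+24]. Lower bounds for local correction under other error requirements appear in [BGJ+10, AJMR14].

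### 1.4 Organization of this paper

Section 2 fixes notation, and Section 3 states the results. Section 4 presents and analyzes the tester. Section 5 proves the matching lower bound. The appendix treats local correction.

## 2 Preliminaries

### 2.1 Notation (functions and edges)

Let $V=\{0,1\}^n$, ordered coordinatewise. We identify points with subsets of $[n]$. The set $E$ consists of the hypercube edges, directed upward, and all paths are directed. Logarithms are base 2.

We write $\overline\sum$ for $2^{-n}\sum$, and $\mathrm{vol}(X)=2^{-n}|X|$. For functions on $V$, the inner product $\langle\cdot,\cdot\rangle$, the $L_2$ norm $\|\cdot\|$ and the norm $\|\cdot\|_1$ refer to the uniform measure. For $e=(x,y)\in E$, put
$$\nabla g(e)=g(y)-g(x),\qquad \nabla^-g(e)=\max\{0,-\nabla g(e)\}.$$
For positive edge weights $w$, put $\|z\|_w^2=\overline\sum_e w_ez_e^2$.

The distance from $f$ to the nearest monotone Boolean function is $\delta(f)$. A pair $x\prec y$ is *violated* if $f(x)=1$ and $f(y)=0$.

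### 2.2 The LCA model

A *local computation algorithm* (LCA) answers queries about an output object by making queries to its input. Once its random seed is fixed, all its answers describe one object. We use the following theorem in the form stated in [LRV22].

**Theorem 1** ([Gha22]). *Given neighbor-list access to a graph with $N$ vertices and maximum degree $\Delta$, there are LCAs for a maximal independent set and for a maximal matching. They make $\mathrm{poly}(\Delta,\log(N/\xi))$ queries and fail with probability at most $\xi$.*

Our own local procedures assign independent random strings to the vertices. The tester draws each string when it is first needed and stores it.

### 2.3 Boolean hypercube

We use two standard facts.

* The largest matching of violated pairs of $f$ has exactly $\delta(f)2^n$ pairs. This follows from König's theorem and the vertex-cover characterization of distance in [FLN+02].
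* Every monotone Boolean $q$ satisfies $\overline\sum_e\nabla q(e)\le\sqrt n$ [BT96].

## 3 Main result and consequences

Let $D(n,\varepsilon)=\min\{n^{1/3},\,n^{1/4}/\sqrt\varepsilon\}$. All testers have two-sided error at most $1/3$.

**Theorem 2** (Tester). *For all $\varepsilon,\gamma\in(0,1/2]$, one can distinguish $\delta(f)\le(1-\gamma)\varepsilon$ from $\delta(f)\ge\varepsilon$ with*
$$\exp\big(D(n,\varepsilon)\cdot\mathrm{poly}(\log(n/\varepsilon),1/\gamma)\big)$$
*adaptive queries.*

**Theorem 3** (Lower bound). *There is a constant $c>0$ with the following property. For large $n$, $\kappa\in(0,1)$ and $2^{-n/2}\le\varepsilon\le c$, distinguishing $\delta(f)\le\kappa\varepsilon$ from $\delta(f)\ge\varepsilon$ requires $\Omega(2^{c\kappa D(n,\varepsilon)})$ adaptive queries.*

Together they give the main result.

**Corollary 4** (Query complexity). *For constant $\kappa\in(0,1)$ and $n^{-O(1)}\le\varepsilon\le c$, tolerant monotonicity testing has query complexity $2^{\tilde\Theta(D(n,\varepsilon))}$.*

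We make no optimality claim for the dependence on $\gamma$ in Theorem 2.

**Corollary 5** (Adaptivity helps). *There are thresholds $\varepsilon_1<\varepsilon_2$ for which $2^{\tilde O(n^{1/3})}$ adaptive queries distinguish $\delta(f)\le\varepsilon_1$ from $\delta(f)\ge\varepsilon_2$, while non-adaptive testers need $2^{\Omega(\sqrt n)}$ queries.*

*Proof.* Theorem 1 of [CDL+24] gives the non-adaptive bound for thresholds with $\varepsilon_1$ and $\varepsilon_2-\varepsilon_1$ both $\Theta(n^{-1/2})$. Apply Theorem 2 with constant $\gamma$. ∎

**Theorem 6** (Local correction). *There is a constant $c>0$ with the following property. Suppose that, for every $f$ with $\delta(f)\le2^{-\lfloor\sqrt n\rfloor}$, an LCA gives access with probability at least $1-c$ to a monotone Boolean function within distance $c$ of $f$. Then the LCA makes $2^{\Omega(\sqrt n)}$ queries.*

## 4 The tester

Fix $f$, $\varepsilon$ and $\gamma$. Let $\delta=\delta(f)$, and let $q$ be a nearest monotone Boolean function. Only the analysis uses $q$.

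Given an integer $L$, a path is *short* if it has at most $L$ edges. A pair $x\prec y$ is *short* if $|y|-|x|\le L$.

### 4.1 The weights

**Definition 7.** Functions $w:E\to[1/L,\Lambda]$ and $b:E\to\{0,1\}$ are *$(L,\Lambda,K)$-good* if:

* **(W1)** every short path $p$ has $\sum_{e\in p}1/w_e\le\Lambda L$;
* **(W2)** if $\delta\le\varepsilon$, then $\|\nabla q-b\|_w^2\le K\varepsilon$.

By Section 2.3, the choice $w\equiv1$, $b\equiv0$ is $(1,1,\sqrt n/\varepsilon)$-good. The next lemma removes the factor $1/\varepsilon$.

**Lemma 8** (Preconditioner). *For each $1\le L\le n$, there is an LCA making $(n/\varepsilon)^{O(L)}$ queries to $f$ that, with probability $0.99$, gives access to an $(L,\Lambda,2\Lambda n/L)$-good pair. Here $\Lambda=O(\log(1/\varepsilon)\log(2L))$.*

*Proof.* **Construction.** Let $X_0$ be the vertex set of a maximal matching of short violated pairs. Then $\mathrm{vol}(X_0)\le2\delta$. Put
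$$A=f^{-1}(1)\setminus X_0,\qquad B=f^{-1}(0)\setminus X_0.$$
No short path leads from $A$ to $B$. Set $b_e=1$ exactly when $e$ goes from $B$ to $A$.

Call an edge *low* if it has no endpoint in $A$, and *high* if it has no endpoint in $B$. On a short path, every edge is low or high, except possibly the edge entering the first vertex in $A$.

Let $I=\lceil\log(1/\varepsilon)\rceil$, and let $\mathcal M$ be the set of powers of two in $[1,L]$. Do the following separately for each $m\in\mathcal M$.

1. Give every edge $2^i$ *slots* of class $i$, for each $0\le i\le I$. A slot of class $i$ has mass $2^{-i}$.
2. A *low chain* is a set of $m(I+1)$ low edges on a common short path. Split it into consecutive blocks $0,\dots,I$ of $m$ edges each, numbered from the bottom. Define *high chains* in the same way from high edges, numbering from the top.
3. A *placement* is a chain together with one class-$i$ slot on each edge of block $i$, for every $i$.
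4. Choose a maximal family of placements that share no slot. Let $\lambda_m(e)\le I+1$ be the total mass of the occupied slots of $e$.

Define
$$w_e=\frac1L\Big(1+\sum_{m\in\mathcal M}m\,\lambda_m(e)\Big),\qquad \Lambda=6(I+1)|\mathcal M|.$$
Then $1/L\le w_e\le 2I+3\le\Lambda$.

**Proof of (W1).** An edge with $\lambda_m(e)<1$ has a free slot in every class. By maximality, no chain consists only of such edges. A short path therefore has at most $2m(I+1)$ edges with $\lambda_m(e)<1$.

If $m$ is the least element of $\mathcal M$ with $\lambda_m(e)<1$, then $w_e\ge m/(2L)$. If there is no such $m$, then $w_e\ge1/2$. Hence
$$\sum_{e\in p}\frac1{w_e}\le2L+\sum_{m\in\mathcal M}2m(I+1)\frac{2L}{m}\le\Lambda L.$$

**Proof of (W2).** Let $H=X_0\cup\{x:f(x)\ne q(x)\}$, so $\mathrm{vol}(H)\le3\varepsilon$. Every edge with $\nabla q(e)\neq b_e$ touches $H$. The summand $1/L$ in $w_e$ thus contributes at most $3\varepsilon n/L$ to $\|\nabla q-b\|_w^2$.

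Edges of chains have $b_e=0$. It remains to bound $\overline\sum_e m\lambda_m(e)\nabla q(e)$ for each $m$.

Consider a chosen placement. The function $q$ changes on at most one of its edges. Suppose this edge is in block $i$, so that the placement contributes $m2^{-i}$.

* Suppose $i<I$. If the chain is low, the endpoints of the edges of block $i+1$ have $q=1$ and lie outside $A$. If it is high, they have $q=0$ and lie outside $B$. In either case they lie in $H$. The contribution is twice the mass of the slots used by block $i+1$.
* Suppose $i=I$. The contribution is at most $\varepsilon$ times the mass of the slots used by block $0$.

The chosen placements share no slot, so
$$\overline\sum_e m\lambda_m(e)\nabla q(e)\le2\,\overline\sum_{e\subseteq H}\lambda_m(e)+\varepsilon\,\overline\sum_e\lambda_m(e)\le7(I+1)n\varepsilon.$$
Summing over $m$ gives
$$\|\nabla q-b\|_w^2\le\big(3+7(I+1)|\mathcal M|\big)\frac{n\varepsilon}L\le\frac{2\Lambda n}L\,\varepsilon.$$

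**Local access.** Theorem 1 gives access to $X_0$ with $n^{O(L)}$ queries. Each family of placements is a maximal independent set in the graph that joins placements sharing a slot. An edge lies in at most $(n/\varepsilon)^{O(L)}$ placements, and these can be listed by reading $A$ and $B$ within distance $L$ of it. Applying Theorem 1 again, once for each $m$, gives access to $w$. ∎

### 4.2 A global view

Fix an $(L,\Lambda,K)$-good pair with $K\ge1$. Set
$$\theta=\Big(\frac\gamma{44}\Big)^2,\qquad J=\Big\lceil\log\frac n\theta\Big\rceil,\qquad \eta=\frac{\theta^3}{8\Lambda J^2},$$
$$T=\Big\lceil\frac4{\eta\gamma}\Big\rceil,\qquad \rho=\sqrt{\frac{\eta\gamma}{8K}},\qquad\zeta=\frac{\eta\gamma\varepsilon}{10^4Tn\Lambda}.$$
For $h:V\to[0,1]$, define the strongly convex function
$$F_h(g)=\|g-h\|^2+\rho^2\|\nabla g-b\|_w^2+\|\nabla^-g\|_w^2 .$$

**Algorithm 1 (the global view).** Set $h_0=f$. For $t=1,\dots,T$:

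1. *Long step.* Compute a function within $L_2$ distance $\zeta$ of the minimizer of $F_{h_{t-1}}$. Clip it to $[0,1]$ to obtain $u_t$.
2. *Shrinking step.* Move each value $u_t(x)$ toward $f(x)$ by $\min\{\eta,|u_t(x)-f(x)|\}$. Call the result $g_t$.
3. *Short step.* Choose a maximal matching of short pairs $x\prec y$ with $g_t(x)-g_t(y)>\theta$, and let $X_t$ be its vertex set. Obtain $h_t$ from $g_t$ by replacing the two values in each matched pair by their average.
4. Estimate, within $\pm\gamma\varepsilon/5$, the score
$$S_t=\|g_t-f\|_1+\frac1{2\eta}\|\nabla^-u_t\|_w^2+\frac{\theta^2}{8\eta}\mathrm{vol}(X_t).$$

Accept if and only if some estimate is at most $(1-\gamma/2)\varepsilon$.

### 4.3 Correctness of Algorithm 1

Correctness follows from Lemmas 9 and 11 below.

**Lemma 9** (Completeness). *If $\delta\le\varepsilon$, then $S_t\le\delta+\gamma\varepsilon/4$ for some $t$.*

*Proof.* We track the squared distance to $q$ through one round, writing $h=h_{t-1}$.

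*Long step.* Let $g^\star$ minimize $F_h$. Strong convexity gives $F_h(q)\ge F_h(g^\star)+\|g^\star-q\|^2$. By (W2) and $\nabla^-q=0$,
$$\|g^\star-q\|^2+\|\nabla^-g^\star\|_w^2\le\|h-q\|^2+\rho^2K\varepsilon\le2.$$
As a function of $g^\star$, the square root of the left side is $\sqrt{1+2n\Lambda}$-Lipschitz and does not increase under clipping. Our choice of $\zeta$ therefore gives
$$\|u_t-q\|^2\le\|h-q\|^2-\|\nabla^-u_t\|_w^2+2\rho^2K\varepsilon.\tag{1}$$

*Shrinking step.* At a fixed point of $V$, let $\alpha=|u_t-f|$, $\beta=|g_t-f|$ and $\chi=|q-f|\in\{0,1\}$. Then $0\le\alpha-\beta\le\eta$ and $(\alpha-\beta)\beta=\eta\beta$. The squared distance to $q$ at this point decreases by
$$(\alpha-\chi)^2-(\beta-\chi)^2=(\alpha-\beta)(\alpha+\beta-2\chi)\ge2\eta(\beta-\chi).$$
Thus
$$\|g_t-q\|^2\le\|u_t-q\|^2-2\eta\big(\|g_t-f\|_1-\delta\big).\tag{2}$$

*Short step.* Consider a matched pair $x\prec y$ with gap $d=g_t(x)-g_t(y)>\theta$. Averaging decreases its two squared errors by a total of $d^2/2+d\,(q(y)-q(x))\ge\theta^2/2$. Thus
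$$\|h_t-q\|^2\le\|g_t-q\|^2-\tfrac{\theta^2}4\mathrm{vol}(X_t).\tag{3}$$

Adding (1)–(3) gives
$$\|h_t-q\|^2\le\|h_{t-1}-q\|^2-2\eta(S_t-\delta)+2\rho^2K\varepsilon.$$
Since $\|h_0-q\|^2=\delta\le\varepsilon$, summing over $t$ yields
$$\min_t S_t\le\delta+\frac\varepsilon{2\eta T}+\frac{\rho^2K\varepsilon}\eta\le\delta+\frac{\gamma\varepsilon}4.\qquad∎$$

For soundness we need flows whose load on each edge is inversely proportional to their length. The next lemma produces them one scale at a time.

**Lemma 10** (Slope halving). *Let $a:V\to[0,1]$ satisfy $\nabla a\ge-s$, where $s>0$. There are $a':V\to[0,1]$ and $\varphi:E\to[0,s/4]$ such that $a'-a$ is the inflow minus the outflow of $\varphi$, and:*

*(a) $\nabla a'\ge-s/2$;*

*(b) $\varphi_e>0$ only if $\nabla a'(e)<-s/4$;*

*(c) $\|a'\|\le\|a\|$, and $\|a'-v\|_1\le\|a-v\|_1$ for every monotone $v:V\to\mathbb R$.*

*Proof.* Write $r_+=\max\{r,0\}$. Let $a'$ minimize $\|g-a\|^2+\overline\sum_e(-\nabla g(e)-s/4)_+^2$ over $g$, and put $\varphi_e=(-\nabla a'(e)-s/4)_+$. The optimality condition says that $a'-a$ is the inflow minus the outflow of $\varphi$. Property (b) is immediate. A maximum point of $a'$ has no inflow and a minimum point has no outflow, so $a'$ takes values in $[0,1]$.

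For (a), choose an edge $(x,y)$ that maximizes $\sigma=a'(x)-a'(y)$, and let $i$ be its direction. Let $x^j$ denote $x$ with coordinate $j$ flipped. For $j\ne i$, the pair $(x^j,y^j)$ is also an edge, so
$$a'(x)-a'(x^j)\ge a'(y)-a'(y^j).$$
The net outflow from $x$ in direction $j$ is a nondecreasing function of the left side. Since $x_j=y_j$, the net outflow from $y$ in direction $j$ is the same function of the right side. In direction $i$, the net outflows from $x$ and $y$ are $(\sigma-s/4)_+$ and its negative. Subtracting the optimality conditions at $x$ and $y$ gives
$$s\ge a(x)-a(y)\ge\sigma+2(\sigma-s/4)_+.$$
Hence $\sigma\le s/2$. This proves (a) and the bound $\varphi\le s/4$.

For (c), note that $a'-v$ decreases along every edge carrying flow. For every nondecreasing $\psi:\mathbb R\to\mathbb R$, it follows that
$$\langle a'-a,\psi(a'-v)\rangle=\overline\sum_e\varphi_e\,\nabla[\psi(a'-v)](e)\le0.$$
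Taking $\psi=\mathrm{sign}$ gives the $L_1$ claim. Taking $\psi$ to be the identity and $v=0$ gives the $L_2$ claim. ∎

**Lemma 11** (Soundness). *If $\delta\ge\varepsilon$, then $S_t\ge(1-\gamma/4)\varepsilon$ for every $t$.*

*Proof.* Drop the subscript $t$. We may assume $S\le\delta$, which implies
$$\|g-f\|_1\le\delta,\qquad \mathrm{vol}(X)\le\theta\delta,\qquad\|\nabla^-u\|_w^2\le\frac{\theta^2\delta}{\Lambda J^2}.\tag4$$
Also $|u-g|\le\eta\le\theta$ everywhere.

*Removing steep descents.* Define
$$a_0(x)=\max\Big(\{0\}\cup\Big\{g(y)-\theta-\frac{|x|-|y|}L:\ y\preceq x,\ y\notin X\Big\}\Big).$$
Then $0\le a_0\le1-\theta$ and $\nabla a_0\ge-1/L$. Maximality of the matching gives
$$g(x)-\theta\le a_0(x)\le g(x)\qquad\text{for }x\notin X.\tag5$$
So $|a_0-(1-\theta)q|\le|g-q|$ outside $X$. By (4), $\|a_0-(1-\theta)q\|_1\le3\delta$.

*Routing.* For $j=1,\dots,J$, apply Lemma 10 to $a_{j-1}$ with $s=2^{1-j}/L$, obtaining $a_j$. By (c), each $a_j$ is within $L_1$ distance $3\delta$ of the monotone function $(1-\theta)q$. Any two of the $a_j$ are therefore within $L_1$ distance $6\delta$.

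Let $\varphi$ be the flow at stage $j$. Decompose it into paths from vertices with net outflow to vertices with net inflow. Their total normalized mass is $\frac12\|a_j-a_{j-1}\|_1\le3\delta$.

By (b), each path has fewer than $4/s$ edges. Since $sL\le1$, it splits into at most $5/(sL)$ short paths. By (W1), the sum of $1/w_e$ along it is at most $5\Lambda/s$. Using $\varphi\le s/4$, we get
$$\overline\sum_e\frac{\varphi_e^2}{w_e}\le\frac s4\cdot\frac{5\Lambda}s\cdot3\delta\le4\Lambda\delta.$$
Cauchy–Schwarz and (4) now give
$$-\langle a_j-a_{j-1},u\rangle\le\overline\sum_e\varphi_e\nabla^-u(e)\le2\sqrt{\Lambda\delta}\,\|\nabla^-u\|_w\le\frac{2\theta\delta}J.$$

Let $d=a_J-a_0$. Summing over the stages gives $-\langle d,u\rangle\le2\theta\delta$. We also have $\|d\|_1\le6\delta$, and $|u-a_0|\le2\theta$ outside $X$. Hence $\langle d,u-a_0\rangle\le12\theta\delta+\mathrm{vol}(X)\le13\theta\delta$. Since $\|a_J\|\le\|a_0\|$,
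$$\|d\|^2\le-2\langle d,a_0\rangle\le30\,\theta\delta.\tag6$$

*Comparing with a maximum matching.* Let $M$ be a matching of $\delta2^n$ violated pairs of $f$. Since $\nabla a_J\ge-\theta/n$, we have $a_J(x)-a_J(y)\le\theta$ whenever $x\prec y$. By (4), (5) and (6),
$$\begin{aligned}\delta-\|g-f\|_1&\le\overline\sum_{(x,y)\in M}\big(g(x)-g(y)\big)\\&\le\overline\sum_{(x,y)\in M}\big(a_0(x)-a_0(y)\big)+2\theta\delta\\&\le3\theta\delta+\sqrt{2\delta}\,\|d\|\ \le\ 11\sqrt\theta\,\delta=\frac{\gamma\delta}4 .\end{aligned}$$
Thus $S\ge\|g-f\|_1\ge(1-\gamma/4)\varepsilon$. ∎

### 4.4 Local implementation

The shrinking step is pointwise, and Theorem 1 implements the short step. It remains to implement the long step.

**Lemma 12** (Local long step). *Let $h:V\to[0,1]$ and $Y=2n\Lambda/(\rho\zeta)$. With probability at least $1-\zeta$, one can give access to a function within $L_2$ distance $\zeta$ of the minimizer $g^\star$ of $F_h$. Each value costs $Y^{O(\rho^{-1}\log Y)}$ queries to $h$, $w$ and $b$.*

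*Proof.* **A contraction.** Let $\nabla^*$ be the adjoint of $\nabla$ for the weighted inner product on edges. Thus $\nabla^*z(x)$ is the inflow minus the outflow of $wz$ at $x$. Both operators have norm at most $\sqrt{2n\Lambda}$.

Put $\psi_e(r)=\rho^2(r-b_e)+\min\{r,0\}$. The optimality condition for $g^\star$ is
$$g^\star-h+\nabla^*\psi(\nabla g^\star)=0.$$
Define
$$G(z)=(\mathrm{Id}+\rho\nabla^*\nabla)^{-1}(h+\rho\nabla^*z),\qquad\Phi(z)=R\big(2\nabla G(z)-z\big),$$
where $R$ acts on each edge by $r+\psi_e(r)/\rho\mapsto r-\psi_e(r)/\rho$.

The function $\psi_e/\rho$ has slopes $\rho$ and $\rho+1/\rho$, so $R$ is $(1-\rho/2)$-Lipschitz. The linear part of $z\mapsto2\nabla G(z)-z$ is self-adjoint, with eigenvalues $2\rho\sigma/(1+\rho\sigma)-1$ for various $\sigma\ge0$. These lie in $[-1,1]$. Hence $\Phi$ contracts $\|\cdot\|_w$ by the factor $1-\rho/2$.

Let $z^\star=\nabla g^\star-\psi(\nabla g^\star)/\rho$. The optimality condition gives $G(z^\star)=g^\star$, and then $\Phi(z^\star)=z^\star$. Since $F_h(g^\star)\le F_h(0)$, we have $\|z^\star\|_w\le Y^{O(1)}$.

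**Evaluating $G$.** The matrix $P=\mathrm{Id}-\nabla^*\nabla/(n\Lambda)$ is symmetric and stochastic. With $\beta=\rho n\Lambda$,
$$(\mathrm{Id}+\rho\nabla^*\nabla)^{-1}=\frac1{1+\beta}\sum_{j\ge0}\Big(\frac\beta{1+\beta}\Big)^jP^j.$$
So $G(z)(x)$ is the expected value of $v=h+\rho\nabla^*z$ at the end of a $P$-walk from $x$ of geometric length.

Let $\widehat G(z)(x)$ be the average over $m\ge(1+\beta)^2$ independent such walks, where a walk longer than $m$ steps contributes zero. Since $P$ is doubly stochastic, the variance averaged over $x$ is at most $\|v\|^2/m$. The bias has norm at most $(\beta/(1+\beta))^m\|v\|\le\|v\|/\sqrt m$. Therefore
$$\mathbb E\,\|\widehat G(z)-G(z)\|^2\le2\|v\|^2/m.\tag7$$

**The iteration.** Start from $z_0=0$, and set $z_{j+1}=R(2\nabla\widehat G(z_j)-z_j)$, using fresh randomness for each $j$. If $\|\widehat G(z_j)-G(z_j)\|\le\xi$, then
$$\|z_{j+1}-z^\star\|_w\le(1-\rho/2)\|z_j-z^\star\|_w+2\sqrt{2n\Lambda}\,\xi.$$
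Take $\xi=Y^{-C}$ and $k=\lceil C\rho^{-1}\log Y\rceil$ for a large constant $C$. If all $k+1$ evaluations of $\widehat G$ have error at most $\xi$, then $\|\widehat G(z_k)-g^\star\|\le\zeta$.

As long as the errors have been at most $\xi$, the iterates have norm $Y^{O(1)}$. By (7), Markov's inequality and a union bound, some $m=Y^{O(1)}$ makes all the errors this small with probability at least $1-\zeta$.

One value of $z_{j+1}$ needs $Y^{O(1)}$ values of $z_j$, $h$, $w$ and $b$. The recursion has depth $k+1$, which gives the claimed cost. ∎

**Proof of Theorem 2.** Implement Algorithm 1 using Lemma 12 and Theorem 1, with fresh seeds in each round. Give each matching failure probability $1/(100T)$.

Each score is the average over $x\in V$ of a quantity in $[0,O(n\Lambda/\eta)]$ that depends only on values at $x$ and its neighbors. Polynomially many random points therefore suffice to estimate all the scores with probability $0.99$. Including the construction of the weights, all components succeed with probability at least $0.96$. Lemmas 9 and 11 then show that the answer is correct.

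Each round multiplies the cost of evaluating one value by at most $n^{O(L)}Y^{O(\rho^{-1}\log Y)}$. The total number of queries to $f$, $w$ and $b$ is thus
$$\exp\Big((L+\sqrt K)\cdot\mathrm{poly}\big(\Lambda,\log(nK/\varepsilon),1/\gamma\big)\Big).$$
Unit weights give $L+\sqrt K=O(n^{1/4}/\sqrt\varepsilon)$. Lemma 8 with $L=\lceil n^{1/3}\rceil$ gives $L+\sqrt K=O(\sqrt\Lambda\,n^{1/3})$, and it evaluates $w$ and $b$ with $(n/\varepsilon)^{O(L)}$ queries to $f$. Use the better of the two choices. ∎

## 5 The lower bound

Our hard functions are unions of terms whose upper halves have been deleted. Making such a function monotone by restoring the deleted halves is cheap when they overlap heavily. We arrange for the overlap to occur only where the terms are invisible, so that detecting it is a collision problem.

### 5.1 The distributions

Let $n$ be large and even. Fix integers $n^{1/4}\le L\le n^{1/3}$ and $1\le k\le L$. Put $t=L^2$ and $r=\lfloor n/t\rfloor$, so that $L\le r\le\sqrt n$. Let
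$$\Sigma=\{x:n/2\le|x|\le n/2+3r\},\qquad\Sigma_0=\{x:n/2\le|x|\le n/2+r\}.$$
Both sets have volume $\Theta(\sqrt n/L^2)$.

A *piece* is a pair $(S,T)$ with $T\subset S\subset[n]$, $|T|=t$ and $|S|=3t$. It *covers* $x$ if $T\subseteq x$. It is *visible* at $x$ if, in addition, $|x\cap S|\le2t$.

A family $\mathcal F$ of pieces defines a function $f$ that is $0$ below $\Sigma$ and $1$ above $\Sigma$. For $x\in\Sigma$, we set $f(x)=1$ exactly when some piece of $\mathcal F$ is visible at $x$.

The number of pieces covering $x$ is $N(x)=\binom{|x|}t\binom{n-t}{2t}$. Since $rt\le n$, it varies by only a constant factor over $\Sigma$. Choose $p$ so that $p\max_{x\in\Sigma}N(x)=1/2$. Put $\sigma=1/\binom{2t+k}t$, which is at least $p$.

* **Far distribution.** Include each piece independently with probability $p$.
* **Close distribution.** Make each set $S$ *active* independently with probability $p/\sigma$. For active $S$, include each piece $(S,T)$ independently with probability $\sigma$.

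Fix $x\in\Sigma$. For a uniformly random piece covering $x$, the variable $Z=|x\cap S|-t$ is hypergeometric. It has variance $\Theta(L^2)$ and mean
$$\frac{2t(|x|-t)}{n-t}=t+O(1+t^2/n)=t+O(L).$$
The last step uses $L^3\le n$. The local limit theorem for this distribution gives
$$\max_s\Pr[Z=s]=O(1/L),\qquad\Pr[t-L\le Z<t]=\Omega(1).\tag8$$
We also use
$$\binom{s-1}t\Big/\binom st=\frac{s-t}s\le\frac23\qquad\text{for }t<s\le3t.\tag9$$

### 5.2 Analysis

**Claim 13.** *For some constant $c_0>0$, the far distribution has $\delta(f)\ge c_0\mathrm{vol}(\Sigma)$ with probability at least $c_0$.*

*Proof.* For each piece, fix a symmetric chain decomposition of the cube $\{0,1\}^{S\setminus T}$. It matches level $t-i$ bijectively with level $t+i$ through comparable pairs.

Suppose the piece covers $x\in\Sigma_0$ and $|x\cap S|=2t-i$ for some $1\le i\le L$. Changing only the coordinates in $S\setminus T$ according to this matching gives a partner $y\succ x$. It lies in $\Sigma$ and has $|y\cap S|=2t+i$.

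Keep the pair $(x,y)$ if the piece belongs to $\mathcal F$ and no other piece of $\mathcal F$ covers $y$. This happens with probability at least $p/2$. Every kept pair is violated. Either endpoint determines the piece, and hence the other endpoint, so the kept pairs form a matching.

By (8), $\mathbb E\,\delta(f)=\Omega(\mathrm{vol}(\Sigma))$. Since $\delta(f)\le\mathrm{vol}(\Sigma)$ always, the claim follows. ∎

**Claim 14.** *The close distribution has $\mathbb E\,\delta(f)=O(k/L)\cdot\mathrm{vol}(\Sigma)$.*

*Proof.* Replacing "visible" by "covers" in the definition of $f$ gives a monotone function. If it differs from $f$ at $x\in\Sigma$, then some piece of $\mathcal F$ covers $x$ and has $|x\cap S|>2t$.

By (8), the expected number of such pieces with $|x\cap S|\le2t+k$ is $O(k/L)$.

For $s>2t+k$, we count active sets instead of pieces. There are $N(x)\Pr[Z=s-t]/\binom st$ sets $S$ with $|x\cap S|=s$. By (8) and (9), the expected number of active ones is
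$$pN(x)\Pr[Z=s-t]\,\frac{\binom{2t+k}t}{\binom st}=O(1/L)\cdot(2/3)^{s-2t-k}.$$
The sum over $s$ is $O(1/L)$. ∎

**Claim 15.** *An adaptive algorithm making $Q$ queries distinguishes the two distributions with advantage at most $Q^2(2/3)^k$.*

*Proof.* We may assume the algorithm is deterministic. Strengthen the oracle as follows. A query $x\in\Sigma$ exposes, one at a time in a fixed order, whether each previously unexposed piece visible at $x$ belongs to $\mathcal F$.

A query exposes at most $1/(2p)$ pieces in total, and at most $\binom{2t}t$ pieces with any given $S$. Put $\beta=\sigma\binom{2t}t$. By (9), $\beta\le(2/3)^k$.

Under the far distribution, each newly exposed piece is present with conditional probability $p$. Under the close distribution, different sets $S$ remain independent given the transcript. There are two cases for a new piece $(S,T)$.

* Suppose the $j$ previously exposed pieces with this $S$ were all absent. By Bayes' rule, the conditional probability lies in $[p(1-\sigma)^j,\,p]$. It differs from $p$ by at most $pj\sigma\le pQ\beta$. Over all exposures, these differences sum to at most $Q^2\beta/2$.
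* Suppose one of them was present. The conditional probability is $\sigma$, which differs from $p$ by at most $\sigma$. For one set $S$, these differences sum to at most $Q\beta$. Under the far distribution, the expected number of sets with a present exposed piece is at most $Q/2$.

Couple the two transcripts one exposure at a time. The probability that they ever differ is at most the expected sum of the differences under the far distribution. This is at most $Q^2\beta$. ∎

**Proof of Theorem 3.** Use the construction in even dimension $n'=2\lfloor n/4\rfloor$. Choose the largest admissible $L$ with $c_0\mathrm{vol}(\Sigma)\ge\varepsilon$. It exists when $\varepsilon$ is below a small constant, and it satisfies $L=\Theta(D(n,\varepsilon))$.

Choose $j\le n/2$ with $2^{-j}c_0\mathrm{vol}(\Sigma)\in[\varepsilon,2\varepsilon)$. Replace $f$ by $f\wedge z_1\wedge\dots\wedge z_j$, where the $z_i$ are new variables, and pad to $n$ variables. This multiplies the distance to monotonicity by exactly $2^{-j}$.

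Take $k=\lfloor c_1\kappa L\rfloor$ for a small constant $c_1$. If $k=0$, the claimed bound is trivial. Otherwise, Claim 14 and Markov's inequality show that the close distribution is $\kappa\varepsilon$-close with probability at least $1-c_0/8$. By Claim 13, the far distribution is $\varepsilon$-far with probability at least $c_0$.

A constant number of repetitions reduces a tester's error to $c_0/8$. It then rejects the far distribution with probability at least $7c_0/8$, and the close distribution with probability at most $c_0/4$. Claim 15 gives $Q=\Omega((3/2)^{k/2})$. ∎

## References

- [AJMR14] P. Awasthi, M. Jha, M. Molinaro, S. Raskhodnikova. Limitations of local filters of Lipschitz and monotone functions. *ACM TOCT*, 2014.
- [AKP19] A. Andoni, R. Krauthgamer, Y. Pogrow. On solving linear systems in sublinear time. *ITCS*, 2019.
- [BB16] A. Belovs, E. Blais. A polynomial lower bound for testing monotonicity. *STOC*, 2016.
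- [BGJ+10] A. Bhattacharyya, E. Grigorescu, M. Jha, K. Jung, S. Raskhodnikova, D. Woodruff. Lower bounds for local monotonicity reconstruction from transitive-closure spanners. *RANDOM*, 2010.
- [BT96] N. Bshouty, C. Tamon. On the Fourier spectrum of monotone functions. *JACM*, 1996.
- [CCC+25] M. Chen, X. Chen, H. Cui, W. Pires, J. Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558.
- [CDL+24] X. Chen, A. De, Y. Li, S. Nadimpalli, R. Servedio. Mildly exponential lower bounds on tolerant testers for monotonicity, unateness, and juntas. *SODA*, 2024.
- [CS24] D. Chakrabarty, C. Seshadhri. Directed hypercube routing, a generalized Lehman–Ron theorem, and monotonicity testing. arXiv:2409.02206.
- [Fer24] R. Ferreira Pinto Jr. Directed isoperimetry and monotonicity testing: a dynamical approach. arXiv:2404.17882.
- [FF25] Y. Fei, R. Ferreira Pinto Jr. On the spectral expansion of monotone subsets of the hypercube. arXiv:2505.02685.
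- [FLN+02] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. *STOC*, 2002.
- [GB17] P. Giselsson, S. Boyd. Linear convergence and metric selection for Douglas–Rachford splitting and ADMM. *IEEE Trans. Automatic Control*, 2017.
- [Gha22] M. Ghaffari. Local computation of maximal independent set. *FOCS*, 2022.
- [KMS18] S. Khot, D. Minzer, M. Safra. On monotonicity testing and Boolean isoperimetric-type theorems. *SIAM J. Computing*, 2018.
- [LM79] P.-L. Lions, B. Mercier. Splitting algorithms for the sum of two nonlinear operators. *SIAM J. Numerical Analysis*, 1979.
- [LRV22] J. Lange, R. Rubinfeld, A. Vasilyan. Properly learning monotone functions via local correction. *FOCS*, 2022.
- [LV23] J. Lange, A. Vasilyan. Agnostic proper learning of monotone functions: beyond the black-box correction barrier. *FOCS*, 2023.
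- [PRR06] M. Parnas, D. Ron, R. Rubinfeld. Tolerant property testing and distance approximation. *JCSS*, 2006.
- [PRW22] R. Pallavoor, S. Raskhodnikova, E. Waingarten. Approximating the distance to monotonicity of Boolean functions. *Random Structures & Algorithms*, 2022.
- [Tal96] M. Talagrand. How much are increasing sets positively correlated? *Combinatorica*, 1996.

## Appendix: Proof of Theorem 6

We plant a term that is visible from a point $x$ but hidden from a point $y\succ x$. Assume $n$ is even, and put $t=\lfloor\sqrt n\rfloor$ and $\Sigma=\{z:n/2\le|z|\le n/2+2t\}$.

Form $\mathcal T$ by including each $t$-subset of $[n]$ independently with probability $p$, where $p\binom{n/2+2t}t=1/4$. Then $p\binom{|z|}t=\Theta(1)$ throughout $\Sigma$. Let $f_{\mathcal T}$ be the monotone function that is $0$ below $\Sigma$, is $1$ above $\Sigma$, and equals the DNF with terms $\mathcal T$ on $\Sigma$.

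Choose $x$ uniformly subject to $n/2\le|x|\le n/2+t$. Choose uniform $t$-sets $T\subseteq x$ and $R\subseteq[n]\setminus x$, and let $y=x\cup R$. Put $f_0=f_{\mathcal T}$ and $f_2=f_{\mathcal T\cup\{T\}}$. Let $f_1$ equal $f_0$ on
$$W=\{z\in\Sigma:\ |z\triangle y|\le n/10,\ |z\cap R|\ge0.9t\},$$
and let it equal $f_2$ elsewhere. Then $\delta(f_1)\le2^{-t}$. Write $\mathcal A^f$ for the output of the LCA, and $Q$ for its query complexity.

**From $x$, the function $f_1$ looks like $f_2$.** Condition on $x$, $\mathcal T$, $T$ and the seed. This fixes the queries made in computing $\mathcal A^{f_2}(x)$, and leaves $R$ uniform. A query can lie in $W$ only if it is within distance $n/10+t$ of $x$. It then contains at most a quarter of $[n]\setminus x$. By Hoeffding's bound, it lies in $W$ with probability $2^{-\Omega(t)}$.

**From $y$, the function $f_1$ looks like $f_0$.** Condition on $y$, $\mathcal T$ and the seed. Each of $T$ and $R$ is then a uniform $t$-subset of $y$. A query $z$ can distinguish $f_1$ from $f_0$ only if $z\in\Sigma\setminus W$ and $T\subseteq z$. If $|y\setminus z|\ge n/100$, then $T\subseteq z$ has probability $2^{-\Omega(t)}$. Otherwise $|z\triangle y|\le n/10$, so $z\notin W$ requires $|R\setminus z|>0.1t$. This also has probability $2^{-\Omega(t)}$.

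**The answers conflict.** Both $x$ and $y$ are independent of $\mathcal T$ and have density $O(1)$ with respect to the uniform measure. Since $\Pr[f_0(y)=1]\le1/4$, we get $\Pr[\mathcal A^{f_0}(y)=1]\le1/4+O(c)$.

Given $x$, the law of $\mathcal T\cup\{T\}$ has density $m/\big(p\binom{|x|}t\big)$ with respect to the law of $\mathcal T$, where $m$ counts the terms contained in $x$. This density has second moment $O(1)$. Since $f_2(x)=1$, Cauchy–Schwarz gives $\Pr[\mathcal A^{f_2}(x)=0]=O(\sqrt c)$.

Therefore $\mathcal A^{f_1}(x)=1$ and $\mathcal A^{f_1}(y)=0$ with probability at least $3/4-O(\sqrt c)-Q\,2^{-\Omega(t)}$. This event violates monotonicity, so its probability is at most $c$. For small $c$, it follows that $Q=2^{\Omega(\sqrt n)}$. ∎
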